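# Unconditional and subsymmetric sequences in large Banach spaces: the exact thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a reflexive Banach space of density $\kappa$ with no unconditional basic sequence if and only if $\kappa$ fails the free set property. Such spaces therefore exist in every density $\aleph_n$, and consistently in every density. We also prove that there is a Banach space of density $\kappa$ with no subsymmetric basic sequence if and only if $\kappa$ is below the first $\omega$-Erdős cardinal. The latter space can be taken uniformly convex.

## 1. Introduction

Banach spaces are real and infinite-dimensional. How large must a space be before it is forced to contain an unconditional, or a subsymmetric, basic sequence? Here *subsymmetric* means uniformly equivalent to all its subsequences.

Following [DLT1, BLT], let $\mathfrak{nc}$ (respectively $\mathfrak{ns}$) be the least density that forces an unconditional (respectively subsymmetric) basic sequence. The subscripts rfl and wcg restrict these definitions to reflexive and to weakly compactly generated spaces. Let $\mathfrak{nc}_{\rm seq}$ be the least $\kappa$ such that every normalized weakly null family $(x_\alpha)_{\alpha<\kappa}$ has an infinite unconditional subfamily. Weakly null means that $(f(x_\alpha))_\alpha\in c_0(\kappa)$ for every functional $f$.

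An *algebra* on $\kappa$ is a countable family of finitary operations on $\kappa$. A set $A$ is *free* if no $\alpha\in A$ lies in the subalgebra generated by $A\setminus\{\alpha\}$. The *free set property* $\mathrm{Fr}(\kappa)$ says that every algebra on $\kappa$ has an infinite free set. Let $\mathfrak{fr}$ be the least such $\kappa$. Let $\kappa(\omega)$ be the first $\omega$-Erdős cardinal, that is, the least $\kappa$ with $\kappa\to(\omega)^{<\omega}_2$. A cardinal that does not exist is given the value $\infty$.

**Previous results.** Gowers and Maurey [GM] constructed a separable reflexive space with no unconditional basic sequence. Ketonen [Ke] proved $\mathfrak{nc},\mathfrak{ns}\le\kappa(\omega)$. Dodos, Lopez-Abad and Todorcevic [DLT1] proved
$$\mathfrak{nc}_{\rm rfl}\le\mathfrak{nc}_{\rm wcg}\le\mathfrak{nc}_{\rm seq}\le\mathfrak{fr},\tag{1}$$
and showed that $\mathfrak{nc}\le\aleph_\omega$ is consistent relative to large cardinals. The best lower bounds known to me are the following.

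| Cardinal | Previous lower bound | This paper |
|---|---|---|
| $\mathfrak{nc}_{\rm rfl}$, $\mathfrak{nc}_{\rm wcg}$ | $>\aleph_1$ [ALT] | $=\mathfrak{fr}$ |
| $\mathfrak{nc}_{\rm seq}$ | $\ge\aleph_\omega$ [LT] | $=\mathfrak{fr}$ |
| $\mathfrak{nc}$ | $>2^{\aleph_0}$ [AT] | $\ge\mathfrak{fr}$, and $=\kappa(\omega)$ if $V=L$ |
| $\mathfrak{ns}$, $\mathfrak{ns}_{\rm rfl}$ | $\ge$ the first Mahlo cardinal [BLT], improving [Od, AM] | $=\kappa(\omega)$ |

**Theorem A.** *If $\kappa$ is infinite and $\mathrm{Fr}(\kappa)$ fails, there is a reflexive Banach space of density $\kappa$ with no unconditional basic sequence. Hence, by (1),*
$$\mathfrak{nc}_{\rm rfl}=\mathfrak{nc}_{\rm wcg}=\mathfrak{nc}_{\rm seq}=\mathfrak{fr}.$$

**Theorem B.** *For every infinite $\kappa<\kappa(\omega)$ there is a uniformly convex space of density $\kappa$, with an unconditional basis, that has no subsymmetric basic sequence. Hence $\mathfrak{ns}=\mathfrak{ns}_{\rm rfl}=\kappa(\omega)$.*

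Problem 1 of Lopez-Abad and Todorcevic [LT] asks for a combinatorial condition on $\kappa$ that yields a reflexive space of density $\kappa$ with no unconditional basic sequence. Theorem A gives a condition that is both necessary and sufficient.

**Corollary C.**

1. *For every $n$ there is a reflexive space of density $\aleph_n$ with no unconditional basic sequence.*
2. *The statement "every reflexive space of density $\aleph_\omega$ contains an unconditional basic sequence" is equiconsistent with a measurable cardinal.*
3. *If $V=L$, then $\mathfrak{nc}=\mathfrak{nc}_{\rm rfl}=\kappa(\omega)$.*
4. *Unless $L$ has an $\omega$-Erdős cardinal, there are reflexive spaces of every density with no unconditional basic sequence. Thus "every sufficiently large Banach space contains an unconditional basic sequence" is equiconsistent with an $\omega$-Erdős cardinal.*

*Proof.* Combine Theorem A and Ketonen's theorem with the following known facts. $\mathrm{Fr}(\aleph_n)$ fails, by Kuratowski's free set theorem. $\mathrm{Fr}(\aleph_\omega)$ is equiconsistent with a measurable cardinal [Ko]. In $L$ one has $\mathfrak{fr}=\kappa(\omega)$ [De, DP]. Finally, $\mathrm{Fr}(\kappa)$ relativizes to $L$, because well-foundedness of the tree of finite free sequences of a constructible algebra is absolute. ∎

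This settles Question 2 of [DLT1], and shows that none of the upper bounds proposed in their Question 1 is provable in ZFC. Whenever $2^{\aleph_0}<\aleph_\omega$, it gives a space of density above the continuum with no unconditional basic sequence, whose existence was asked about in [DLT2]. I do not determine $\mathfrak{nc}$ itself in every model of ZFC.

**Method.** We use the coding of Maurey and Rosenthal [MR] and the rapidly increasing sequences of Schlumprecht and Gowers–Maurey [Sch, GM], in mixed Tsirelson form. We also use repeated averages as in [AMT], and the diagonal of a conditional Schauder sum as in [AF].

The obstacle in large density is that a coding by integers is far from injective. A special functional has many copies, and these may act on a given subspace in uncontrolled ways. We make the norming set invariant under the partial isomorphisms of an algebra on $\kappa$, and under certain combinations of them called transfers. Proposition 4.1 then shows that, on a suitable block sequence, the action of all copies is described by a single absolutely summable sequence. This replaces the tree-like property of the usual coding.

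Sections 2–5 prove Theorem A and assume that $\mathrm{Fr}(\kappa)$ fails. Section 6 is independent of them and proves Theorem B.

## 2. The algebra and its transfers

The first lemma is a version of a classical argument about free sets (compare [De, Ko]).

**Lemma 2.1.** *There is an algebra on $\kappa$ with no infinite strictly decreasing sequence of subalgebras, whose operations include $\min$, a bijection $\langle\cdot,\cdot\rangle:\kappa^2\to\kappa$, and the two coordinates of its inverse.*

*Proof.* Take an algebra with no infinite free set and add the listed operations. Add Skolem functions, so that every nonempty subalgebra is an elementary substructure. There is still no infinite free set.

Suppose $M_0\supsetneq M_1\supsetneq\cdots$ are subalgebras, and put $\xi_n=\min(M_n\setminus M_{n+1})$. Suppose that $\xi_n=u(\bar\eta,\bar a)$ for a term $u$, ordinals $\bar\eta$ below $\xi_n$, and $\bar a$ in $M_{n+1}$. By elementarity we can take $\bar\eta$ in $M_n\cap\xi_n\subseteq M_{n+1}$. This gives $\xi_n\in M_{n+1}$, which is false. So no such representation exists, and any increasing subsequence of the distinct ordinals $\xi_n$ is free. This is a contradiction. ∎

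Fix this algebra, and write $t$ for the operation $\langle\alpha,\beta\rangle\mapsto\alpha$. We treat constants as unary operations, so $\emptyset$ is a subalgebra.

Let $\Pi$ be the set of isomorphisms between subalgebras, identified with their graphs. It is closed under composition of partial maps. It is a compact subset of $2^{\kappa\times\kappa}$, because being the graph of an injection and being closed under the coordinatewise operations are closed conditions.

**Lemma 2.2.** *If $\tau,\tau'\in\Pi$ have the same domain $M$ and $\tau M\subseteq\tau'M$, then $\tau=\tau'$.*

*Proof.* The map $\zeta=\tau'^{-1}\tau$ embeds $M$ into itself. The decreasing sequence $\zeta^nM$ stabilizes, so injectivity gives $\zeta M=M$. Since $\zeta$ preserves $\min$, it is an automorphism of a well-order. Hence it is the identity. ∎

The next lemma lets a countable coding imitate exact isomorphisms.

**Lemma 2.3.** *There is a map $\mathrm{tp}$ from the finite subsets of $\kappa$ into a countable set with the following property. If $\mathrm{tp}(S)=\mathrm{tp}(S')$, then $|S|=|S'|$ and the increasing bijection $p:S\to S'$ satisfies:*

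*(i) $p(t\alpha)=t(p\alpha)$ whenever $\alpha,t\alpha\in S$;*

*(ii) for every $\pi\in\Pi$ there is $\pi'\in\Pi$ with $(\pi\circ p)\cap S^2=\pi'\cap S^2$.*

*Proof.* We choose a finite list of true equations and inequations between terms in the elements of $S$. Let $\mathrm{tp}(S)$ consist of $|S|$ and this list, with the $i$th element of $S$ replaced by the $i$th variable. Then $p$ preserves every statement on the list. First list the equations needed for (i).

Next consider each relation $R\subseteq S^2$ that is not of the form $\pi'\cap S^2$ with $\pi'\in\Pi$. Write $R=\{(a_i,b_i)\}_i$ and put $G=\{(u(\bar a),u(\bar b)):u\text{ a term}\}$.

- If $G\notin\Pi$, some equation holds for exactly one of $\bar a,\bar b$. List whichever of this equation and its negation holds for $\bar a$.
- If $G\in\Pi$, some pair $(a,b)=(u(\bar a),u(\bar b))$ lies in $S^2\setminus R$. List the equation $a=u(\bar a)$.

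Suppose $(\pi\circ p)\cap S^2=R$, so that $\pi p\bar a=\bar b$. Then $p\bar a$ and $\bar b$ satisfy the same equations, which is impossible in the first case. In the second case $\pi pa=\pi u(p\bar a)=b$, so $(a,b)\in R$, again a contradiction. ∎

A partial injection $p$ of $\kappa$ acts linearly on $c_{00}(\kappa)$: put $pe_\alpha=e_{p\alpha}$ if $\alpha\in\operatorname{dom}p$, and $pe_\alpha=0$ otherwise. For an operator $T$ in the linear span of $\Pi$, put
$$c(T)=\inf\Big\{\sum|a_i|:\ T=\sum a_i\pi_i,\ \pi_i\in\Pi\Big\}.$$
Then $c(TT')\le c(T)c(T')$.

Call $T\in\operatorname{span}\Pi$ a **transfer** if there are $D\subseteq\kappa$, $\rho:D\to\kappa$ and $\theta:D\to\{\pm1\}$ such that
$$(Tf)(\beta)=\theta(\beta)f(\rho\beta)\quad(\beta\in D),\qquad (Tf)(\beta)=0\quad(\beta\notin D),$$
and the following condition holds.

**(T)** If $\beta,t^k\beta\in D$ and $0\le i\le k$, then $t^i\beta\in D$, $\rho(t^i\beta)=t^i(\rho\beta)$ and $\theta(t^i\beta)=\theta(\beta)$.

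The operators $\pm\pi$, for $\pi\in\Pi$, are transfers. A product $T_2T_1$ of transfers is a transfer. Its data are $D=\rho_2^{-1}(D_1)$, $\rho=\rho_1\rho_2$ and $\theta=\theta_2\cdot(\theta_1\circ\rho_2)$, and (T) follows by applying (T) first for $T_2$ and then for $T_1$. Since $|\rho^{-1}(\alpha)|=\|Te_\alpha\|_1\le c(T)$, every transfer satisfies
$$\|Tf\|_q\le c(T)^{1/q}\|f\|_q\qquad(1\le q<\infty).\tag{2}$$

Here is the example we need. Let $\tau_1,\dots,\tau_R\in\Pi$ have ranges $M_1,\dots,M_R$, and let $\theta_r=\pm1$. Then
$$T=\sum_{r\le R}\theta_r\Big(\prod_{s\ne r}(\mathrm{id}_\kappa-\mathrm{id}_{M_s})\Big)\tau_r\tag{3}$$
is a transfer. Its set $D$ consists of the points lying in exactly one $M_r$, and at such a point $\rho=\tau_r^{-1}$ and $\theta=\theta_r$. To check (T), let $\beta\in D\cap M_r$ and $t^k\beta\in D$. Every $t^i\beta$ lies in $M_r$. So $t^k\beta$ lies in no other $M_s$, and therefore neither does $t^i\beta$ for $i\le k$.

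## 3. A conditional sum of the spaces $\ell_{1+1/n}(\kappa)$

Let $\mathbb N=\{1,2,\dots\}$ and $Z_0=c_{00}(\mathbb N\times\kappa)$. We use $Z_0$ for both vectors and functionals, with the usual pairing. The $n$th *level* of $x$ is $x(n)\in c_{00}(\kappa)$. Operators on $c_{00}(\kappa)$ act on $Z_0$ level by level.

The *range* $\operatorname{ran}x$ is the smallest interval of $\mathbb N$ containing all $n$ with $x(n)\ne0$. We write $x_1<x_2<\cdots$ if the ranges of the nonzero terms are successive. A *block sequence* is such a sequence of nonzero vectors in $Z_0$. For an interval $E\subseteq\mathbb N$, the vector $Ex$ is the restriction of $x$ to the levels in $E$.

An **admissible operator** is an operator $\lambda TE$, where $T$ is a transfer, $E$ is a nonempty (possibly infinite) interval, $\lambda\in\mathbb Q\cap[0,1]$, and
$$\lambda^{\min E}\,c(T)\le1.$$
Admissible operators are closed under composition. They include $0$, the interval projections, and $\pm\pi$ for $\pi\in\Pi$. By (2), they do not increase the $\ell_{n+1}$-norm of the $n$th level.

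Put $n_0=1$ and, for $j\ge1$,
$$m_j=2^{2^j},\qquad s_j=2^{j+1},\qquad n_j=m_j^2\,(2n_{j-1})^{s_j+1}.$$
Thus $2^{s_j}=m_j^2=m_{j+1}$.

A *record* is a tuple $(f_1,\dots,f_i;S,r)$, where $S\subseteq\kappa$ is finite, $r\in\mathbb N$, and $f_1,\dots,f_i\in Z_0$ are rational-valued and supported in $\mathbb N\times S$. Two records are *equivalent* if they have the same $i$, the same $r$ and the same $\mathrm{tp}(S)$, and the increasing bijection between their sets carries one list of functionals to the other. There are countably many equivalence classes. Fix a map $\sigma$ from records to even positive integers that takes equal values exactly on equivalent records.

Let $W_j$ $(j\ge0)$ be the smallest sets satisfying the following rules, where $W=\bigcup_jW_j$.

- $W_0$ consists of the rational $f\in Z_0$ supported on a single level $n$ with $\|f(n)\|_{n+1}\le1$.
- If $j\ge2$ is even, $d\le n_j$, and $f_1<\dots<f_d$ lie in $W$, then $m_j^{-1}\sum f_i\in W_j$.
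- If $j$ is odd, $O$ is admissible, and $(f_i)_{i\le n_j}$ is $j$-special, then $m_j^{-1}O\sum f_i\in W_j$.

Here $f_1<\dots<f_{n_j}$ is **$j$-special** if $f_i\in W_{j_i}$ for even integers $n_j<j_1<j_2<\cdots$, and for each $i<n_j$ we have $j_{i+1}=\sigma(f_1,\dots,f_i;S_i,r_i)$ for some $S_i,r_i$.

Induction on the construction gives three facts. Each $W_j$ is invariant under admissible operators. For $j\ge1$, each member of $W_j$ is $m_j^{-1}$ times a sum of at most $n_j$ successive members of $W$. Each $f\in W$ is rational and satisfies $\|f(n)\|_{n+1}\le1$ for all $n$.

Let $Z$ be the completion of $Z_0$ under $\|x\|=\sup_{f\in W}f(x)$. Then $\|Ex\|\le\|x\|$ and
$$\max_n\|x(n)\|_{1+1/n}\le\|x\|\le\|x\|_\Sigma:=\sum_n\|x(n)\|_{1+1/n}.$$
So the levels form a Schauder decomposition of $Z$ into the spaces $\ell_{1+1/n}(\kappa)$. The main step toward Theorem A is the following.

**Theorem 3.1.** *$Z$ is reflexive, and no block sequence is unconditional.*

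The rest of this section contains the standard estimates. Let $\|x\|_{(N)}$ be the supremum of $\sum_r\|E_rx\|$ over families of at most $N$ disjoint intervals. From the definitions,
$$|f(x)|\le m_j^{-1}\min\{\|x\|_{(n_j)},\|x\|_\Sigma\}\qquad(f\in W_j,\ j\ge1),\tag{4}$$
$$\Big\|\sum_{i\le d}x_i\Big\|\ge m_j^{-1}\sum_{i\le d}\|x_i\|\qquad(x_1<\dots<x_d,\ d\le n_j,\ j\ge2\text{ even}).\tag{5}$$
Two families of $N$ disjoint intervals have fewer than $2N$ intersecting pairs. Hence
$$\|x_1+\dots+x_N\|_{(N)}\le2N\max_i\|x_i\|\qquad(x_1<\dots<x_N).\tag{6}$$

Call a block sequence $(y_k)$ **$C$-flat** if $\limsup_k\|y_k\|_{(N)}\le C$ for every $N$.

**Lemma 3.2.** *The span of any block sequence contains a normalized $4$-flat block sequence.*

*Proof.* Fix $N$. We claim that every tail of the span contains nonzero $x_1<\dots<x_N$ with $\|\sum x_i\|\ge\frac N2\max\|x_i\|$. Otherwise, by iteration, a sum of $N^s$ successive unit vectors in that tail has norm at most $(N/2)^s$. Take $j$ even with $n_{j-1}\ge N$, and $s=s_j$. Then $N^s\le n_j$, and (5) gives $N^s/m_j\le N^s/m_j^2$, which is false.

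By (6), the normalization $y$ of $\sum x_i$ satisfies $\|y\|_{(N)}\le4$. Choose such vectors successively for $N=1,2,\dots$. ∎

A finite block sequence $(x_i)_{i\le d}$ is a **$(C,j)$-RIS** if there are integers $j\le l_1<\dots<l_d$ with
$$\|x_i\|_{(n_{l_i})}\le C,\qquad\sum_{i'<i}\|x_{i'}\|_\Sigma\le Cm_{l_i}.$$
If $C'>C$, every tail of a $C$-flat sequence contains a $(C',j)$-RIS of any given length. Indeed, at each step we choose $l_i$ large, and then any sufficiently late term can serve as $x_i$.

**Lemma 3.3.** *Let $(x_i)_{i\le n_j}$ be a $(C,j)$-RIS. For an interval $I$ of indices, write $x_I=\sum_{i\in I}x_i$.*

*(a) If $f\in W_l$ and $l\ge1$, then $|f(x_I)|\le C(2+|I|/m_l)$.*

*(b) Let $A\ge2$ and let $s\le s_j$ be a positive integer. Suppose $|f(x_I)|\le C(A+2^{-s}|I|)$ for all $f\in W_j$ and all $I$. Then*
$$\Big\|\sum_ix_i\Big\|_{(n_{j-1})}\le Cn_j\big(Am_j^{-2}+2^{-s}\big).$$

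*(c) The vector $x=\frac{m_j}{n_j}\sum_ix_i$ satisfies*
$$\|x\|_{(n_{j-1})}\le C(1+2/m_j),\qquad |f(x)|\le\frac{3C}{m_{\min(j,l)}}\quad(f\in W_l,\ 1\le l\ne j).$$

*Proof.* (a) Let $i_0$ be the last index with $l_{i_0}<l$, or $0$ if there is none. By (4), each term after $i_0$ contributes at most $C/m_l$, and the terms before $i_0$ contribute at most $C$ in total. The term $i_0$ contributes at most $C$.

(b) Put $N=n_{j-1}$. We first show that for $B\ge1$ and $b\ge0$,
$$\big(\forall I\ \ \|x_I\|\le C(B+b|I|)\big)\ \Longrightarrow\ \big(\forall I\ \ \|x_I\|_{(N)}\le C(2NB+b|I|)\big).\tag{7}$$
We may assume that the intervals $E_r$ partition $\mathbb N$. Fewer than $N$ of the $x_i$ have a range meeting two of them, and each such vector contributes at most $\|x_i\|_{(N)}\le C$. For each $r$, the indices $i\in I$ with $\operatorname{ran}x_i\subseteq E_r$ form an interval. These intervals together contribute at most $C(NB+b|I|)$. This proves (7).

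The hypothesis of (b) also holds for $f\in W_l$ with $l>j$, by (a), and trivially for $f\in W_0$. For $f\in W_l$ with $1\le l<j$, (4) gives $|f(x_I)|\le\frac12\|x_I\|_{(N)}$. Starting from the triangle inequality and using (7), we obtain by induction
$$\|x_I\|\le C\big(A(2N)^u+2^{-u}|I|\big)\qquad(u=0,1,\dots,s).$$
Apply (7) once more and use $(2N)^{s+1}\le n_j/m_j^2$.

(c) By (a), part (b) applies with $A=2$ and $2^s=m_j$. This gives the first inequality. For $l<j$ the second follows from the first and (4). For $l>j$ it follows from (a), since $m_l,n_j\ge m_j^2$. ∎

**Reflexivity of $Z$.** A shrinking, boundedly complete Schauder decomposition into reflexive spaces spans a reflexive space [Sa]. Our decomposition is boundedly complete by (5), since $n_j/m_j\to\infty$.

Suppose it is not shrinking. Then some norm-one functional is at least $\delta>0$ on every term of a normalized block sequence. By (6), successive averages of increasing length form a $2$-flat sequence, on which the functional is still at least $\delta$. Extract a $(3,j)$-RIS of length $n_j$. Lemma 3.3(c) gives $\delta m_j\le6$ for every $j$, a contradiction.

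## 4. The action of partial isomorphisms on a block subspace

Fix a block sequence and let $Y\subseteq Z_0$ be its linear span. A **pair** is a couple $(x,f)\in Y\times W$ with $\operatorname{ran}f\subseteq\operatorname{ran}x$ and $f(x)=1$.

**Proposition 4.1.** *There exist:*

- *a constant $C\ge1$ and pairs $(y_k,y_k^*)$ such that $(y_k)$ is $C$-flat and $\|y_k\|\le C$;*
- *ordinals $\gamma_k$ with $t\gamma_{k+1}=\gamma_k$;*
- *a finite or infinite sequence $(\tau_\nu)$ in $\Pi$, each member defined at every $\gamma_k$, and reals $a_\nu$ with $\sum|a_\nu|\le2C$;*

*with the following property. For an operator $U$ on $c_{00}(\kappa)$, put*
$$\Phi_k(U)=(Uy_k^*)(y_k),\qquad v_k(U)=\sum_{\nu\le k}a_\nu\,(Ue_{\gamma_k})(\tau_\nu\gamma_k).$$
*Then $\Phi_k(\pi)-v_k(\pi)\to0$ for every $\pi\in\Pi$.*

*Proof.* **Step 1: a minimal subalgebra.** Take a normalized $4$-flat block sequence $(y_k)$ in $Y$. Take $h_k\in W$ with $\operatorname{ran}h_k\subseteq\operatorname{ran}y_k$ and $h_k(y_k)\ge1/2$.

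Consider the $\tau\in\Pi$ with countable domain for which $(\tau h_k)(y_k)\not\to0$. One example is the identity on the subalgebra generated by all ordinals occurring in the $h_k$. By Lemma 2.1 we can choose such a $\tau$ whose domain is minimal under inclusion.

Pass to a subsequence on which $|(\tau h_k)(y_k)|\ge\delta>0$. Put $y_k^*=\tau h_k$, replace $y_k$ by $y_k/y_k^*(y_k)$, and set $C=4/\delta$. Let $M$ be the range of $\tau$. It is a nonempty countable subalgebra, and each $y_k^*$ is supported in $\mathbb N\times M$.

If $\pi\in\Pi$ and $M\not\subseteq\operatorname{dom}\pi$, then $\pi\tau$ has a strictly smaller domain than $\tau$. Therefore
$$\Phi_k(\pi)\to0\qquad\text{whenever }\pi\in\Pi\text{ and }M\not\subseteq\operatorname{dom}\pi.\tag{8}$$

**Step 2: summability.** Let $\Pi_M$ be the set of members of $\Pi$ with domain exactly $M$. We claim that for distinct $\tau_1,\dots,\tau_R\in\Pi_M$,
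$$\limsup_k\sum_{r\le R}|\Phi_k(\tau_r)|\le2C.\tag{9}$$

Fix signs $\theta_r$ and let $T$ be the transfer (3). Expand the products in (3). Then $T-\sum\theta_r\tau_r$ is a linear combination of maps $\mathrm{id}_{M'}\circ\tau_r$, where $M'$ is a subalgebra of $\tau_sM$ for some $s\ne r$. By Lemma 2.2, none of these maps is defined on all of $M$. So (8) gives
$$\Phi_k(T)-\sum_r\theta_r\Phi_k(\tau_r)\to0.$$
For large $k$, the operator $\frac12TE$ with $E=\operatorname{ran}y_k$ is admissible. Hence $\frac12Ty_k^*\in W$ and $|\Phi_k(T)|\le2C$. There are finitely many choices of signs, so (9) follows.

**Step 3: convergence.** Fix $\varepsilon>0$. As long as there is a new $\pi\in\Pi_M$ with $\limsup|\Phi_k(\pi)|>\varepsilon$, pass to a subsequence on which $|\Phi_k(\pi)|>\varepsilon$ throughout. By (9), this stops after at most $2C/\varepsilon$ steps. Do this for $\varepsilon=1,\frac12,\frac13,\dots$ and diagonalize.

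Now $\Phi_k\to0$ on $\Pi_M$ outside a countable set, which we list without repetitions as $(\tau_\nu)$. After one more diagonalization, $\Phi_k(\tau_\nu)\to a_\nu$ for each $\nu$. By (9), $\sum|a_\nu|\le2C$. Since $\Phi_k(\pi)$ depends only on $\pi|_M$, (8) gives
$$\Phi_k(\pi)\to\sum_{\nu:\ \tau_\nu\subseteq\pi}a_\nu\qquad(\pi\in\Pi).\tag{10}$$

**Step 4: the ordinals $\gamma_k$.** Enumerate $M$ as $\alpha_1,\alpha_2,\dots$, allowing repetitions. Put $\gamma_1=\alpha_1$ and $\gamma_{k+1}=\langle\gamma_k,\alpha_{k+1}\rangle$. For $\pi\in\Pi$, the number $(\pi e_{\gamma_k})(\tau_\nu\gamma_k)$ is $1$ if $\pi$ is defined and agrees with $\tau_\nu$ on $\alpha_1,\dots,\alpha_k$. Otherwise it is $0$. By dominated convergence, $v_k(\pi)$ has the same limit as in (10). ∎

We now turn this pointwise convergence into uniform approximation, using only averages that the norm permits.

A **mixture** is a triple $(x,f,\mu)$, where $(x,f)$ is a pair, $\mu$ is a finitely supported probability measure on $\mathbb N$, and
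$$(\pi f)(x)=\sum_k\mu(k)\Phi_k(\pi)\qquad(\pi\in\Pi).$$
Its **error** is
$$\sup_{\pi\in\Pi}\Big|(\pi f)(x)-\sum_k\mu(k)v_k(\pi)\Big|.$$

A sequence of mixtures $(x_i,f_i,\mu_i)$ is **good** if $(x_i)$ is a $C$-flat block sequence and the $\mu_i$ have successive supports. For example, $(y_k,y_k^*,\delta_k)$ is good, where $\delta_k$ is the point mass at $k$. Good sequences can be diagonalized: given countably many of them, choosing a sufficiently late term from each in turn produces a good sequence.

For even $j$, the **$j$-average** of $n_j$ terms of a good sequence is
$$\Big(\frac{m_j}{n_j}\sum x_i,\ \ \frac1{m_j}\sum f_i,\ \ \frac1{n_j}\sum\mu_i\Big).$$
Its functional belongs to $W_j$. It is a mixture, because $\pi$ preserves levels and so $(\pi f_i)(x_{i'})=0$ for $i\ne i'$. Its error is at most the largest error of its terms.

**Lemma 4.2.** *There is a good sequence whose errors tend to $0$.*

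*Proof.* Let $\mathcal H\ni\emptyset$ be a hereditary family of finite subsets of $\mathbb N$. Assume that it is compact, that is, no infinite set has all its finite subsets in $\mathcal H$. Write $\mu[\mathcal H]=\sup_{s\in\mathcal H}\mu(s)$. We claim that some good sequence satisfies $\mu_i[\mathcal H]\to0$.

We use induction on the rank of $\mathcal H$ as a well-founded tree under end-extension. The case $\mathcal H=\{\emptyset\}$ is trivial. Otherwise, for $b\in\mathbb N$ put
$$\mathcal H_b=\{\emptyset\}\cup\{s\neq\emptyset:\ \{a\}\cup s\in\mathcal H\text{ for some }a\le b\text{ with }a<\min s\}.$$
These families are hereditary and increase with $b$. Each is a finite union of trees of smaller rank than $\mathcal H$, so it has smaller rank. By the inductive hypothesis and diagonalization, there is a good sequence with $\mu_i[\mathcal H_b]\to0$ for every $b$.

Given an even $j$, select $n_j$ terms from any tail of this sequence so that the vectors form a $(C+1/j,j)$-RIS. Arrange also that each selected measure after the first satisfies $\mu_i[\mathcal H_b]\le1/j$, where $b$ is the largest point in the supports of those selected before it. Let $(x,f,\mu)$ be the $j$-average of these terms.

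If $s\in\mathcal H$ meets the support of one selected measure, then its intersection with any later support lies in the corresponding $\mathcal H_b$. Together with Lemma 3.3(c), this gives
$$\mu[\mathcal H]\le\frac1{n_j}+\frac1j,\qquad\|x\|_{(n_{j-1})}\le\Big(C+\frac1j\Big)\Big(1+\frac2{m_j}\Big).$$
Successive such averages, for $j=2,4,\dots$, form a good sequence that proves the claim.

The functions $\Phi_k-v_k$ are continuous on the compact space $\Pi$, bounded by $3C$, and pointwise null. So for each $\varepsilon>0$ the hereditary family
$$\mathcal H^\varepsilon=\{s\text{ finite}:\ \exists\pi\in\Pi\ \ \forall k\in s\ \ |\Phi_k(\pi)-v_k(\pi)|\ge\varepsilon\}$$
is compact. The error of a mixture is at most $\varepsilon+3C\mu[\mathcal H^\varepsilon]$. Apply the claim for $\varepsilon=1,\frac12,\frac13,\dots$ and diagonalize. ∎

Take a $(2C,j)$-RIS far out in this sequence and form its $j$-average. Lemma 3.3(c) then gives the following.

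**Corollary 4.3.** *For every even $j\ge2$ and every $\varepsilon>0$ there is a mixture $(x,f,\mu)$ of error at most $\varepsilon$, with $\min\operatorname{ran}x$ and $\min\operatorname{supp}\mu$ as large as we wish, such that*
$$f\in W_j,\qquad\|x\|_{(n_{j-1})}\le3C,\qquad|g(x)|\le\frac{6C}{m_{\min(j,l)}}\quad(g\in W_l,\ 1\le l\ne j).$$

## 5. Proofs of Theorem 3.1 and Theorem A

Keep $Y$ and the objects of Section 4. Fix an odd $j$ and put $d=n_j$. Start with an even $j_1>n_j$ and $b_0=1$. For $i=1,\dots,d$, make the following choices.

1. Take a mixture $(x_i,f_i,\mu_i)$ from Corollary 4.3 for the index $j_i$, with error at most $d^{-2b_{i-1}-1}$. Require $\min\operatorname{ran}x_i\ge2b_{i-1}$, and that $\operatorname{supp}\mu_i$ lie after the earlier supports. Put $b_i=\max\operatorname{ran}x_i$.
2. Take a finite $S_i\subseteq\kappa$ such that $\mathbb N\times S_i$ supports $x_1,f_1,\dots,x_i,f_i$. Require also that $S_i$ contain all $\gamma_k$ with $k\le\max\operatorname{supp}\mu_i$, together with the corresponding $\tau_\nu\gamma_k$ for $\nu\le k$.
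3. Put $j_{i+1}=\sigma(f_1,\dots,f_i;S_i,r_i)$. Different values of $r_i$ give different values of $\sigma$. So we can choose $r_i$ such that $j_{i+1}>j_i$ and $m_{j_{i+1}-1}\ge\sum_{i'\le i}\|x_{i'}\|_\Sigma$.

The sequence $(f_i)_{i\le d}$ is $j$-special, so
$$\Big\|\sum_{i\le d}x_i\Big\|\ge\frac{n_j}{m_j}.\tag{11}$$
The vectors $z_i=(-1)^ix_i$ form a $(3C,j)$-RIS, with $l_i=j_i-1$.

**Claim.** *For every $g\in W_j$ and every interval $I$, we have $|g(z_I)|\le24C$.*

*Proof.* Write $g=m_j^{-1}O\sum_{i'}f'_{i'}$, where $O=\lambda TE$ is admissible and $(f'_{i'})$ is $j$-special with indices $j'_{i'}$. We bound the sum of the terms $(Of'_{i'})(z_i)$ over $i'\le d$ and $i\in I$. Each term has modulus at most $\|x_i\|\le3C$.

*Reduction to diagonal terms.* We have $Of'_{i'}\in W_{j'_{i'}}$, and both $m_{j'_{i'}}$ and $m_{j_i}$ are at least $d^2$. By Corollary 4.3, the moduli of the terms with $j'_{i'}\ne j_i$ sum to at most $6C$.

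Among the terms with $j'_{i'}=j_i$, at most one has $i=1$ and at most one has $i'=1$. For every other such term, the two records defining the indices are equivalent, so $i=i'$. If there is no $i>1$ with $j_i'=j_i$, the claim follows.

Otherwise let $i^*+1$ be the largest such $i$, and put $S=S_{i^*}$. Equivalence of the two records of length $i^*$ gives a map $p$ on $S$ that satisfies Lemma 2.3, with $f'_i=pf_i$ for all $i\le i^*$. Apart from the terms with $i=i'\le i^*$, at most three terms have equal indices. So all terms other than those with $i=i'\le i^*$ contribute at most $15C$. It remains to show that
$$\Big|\sum_{i\in I,\ i\le i^*}(-1)^i(\lambda TEpf_i)(x_i)\Big|\le9C.\tag{12}$$

Only the indices $i$ for which $\operatorname{ran}x_i$ meets $E$ contribute to (12), and they form an interval. Discard its first and last elements, at a cost of $6C$, and call the remaining interval $J$. Put $q=\min E$. For $i\in J$ we have $\operatorname{ran}x_i\subseteq E$ and $q\le b_{i-1}$. We must show that
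$$\Delta=\lambda\sum_{i\in J}(-1)^i(Tpf_i)(x_i)$$
has modulus at most $3C$.

*Case 1: $\lambda\le d^{-2}$.* For $i\in J$, the interval $E_i=\operatorname{ran}x_i$ satisfies $\min E_i\ge2q$. Since $d\lambda\le\lambda^{1/2}$,
$$(d\lambda)^{\min E_i}c(T)\le\lambda^qc(T)\le1.$$
Thus $d\lambda TE_i$ is admissible. As $pf_i=f_i'\in W$, it follows that $d\lambda Tpf_i\in W$. So each term of $\Delta$ has modulus at most $3C/d$, and $|\Delta|\le3C$.

*Case 2: $\lambda>d^{-2}$.* Now $c(T)\le d^{2q}\le d^{2b_{i-1}}$ for $i\in J$. Consider the linear form
$$L_i(U)=(Uf_i)(x_i)-\sum_k\mu_i(k)v_k(U).$$
By the choice of $S$, it depends only on the matrix entries of $U$ indexed by $S\times S$. Lemma 2.3(ii) therefore shows that $|L_i(\pi p)|$ is at most the error of the $i$th mixture, for every $\pi\in\Pi$. By linearity,
$$|L_i(Tp)|\le c(T)\,d^{-2b_{i-1}-1}\le1/d.$$
Consequently
$$|\Delta|\le1+\Big|\sum_{i\in J}(-1)^i\sum_k\mu_i(k)v_k(Tp)\Big|\le1+\max\Big|\sum_{i\in J}(-1)^iv_{k_i}(Tp)\Big|.\tag{13}$$
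The maximum is over all choices $k_i\in\operatorname{supp}\mu_i$, and every such sequence $(k_i)$ is increasing.

Let $(D,\rho,\theta)$ be the data of $T$. For $k\le\max\operatorname{supp}\mu_{i^*}$ we have $v_k(Tp)=\sum_\nu a_\nu w_\nu(k)$, where
$$w_\nu(k)=\begin{cases}\theta(\tau_\nu\gamma_k)&\text{if }\nu\le k,\ \ \tau_\nu\gamma_k\in D\ \text{ and }\ \rho(\tau_\nu\gamma_k)=p\gamma_k,\\0&\text{otherwise.}\end{cases}$$
Both sequences $\tau_\nu\gamma_k$ and $p\gamma_k$ are shifted back one step by $t$. For the first this holds because $\tau_\nu\in\Pi$, and for the second by Lemma 2.3(i). So if $k<k'$ and $w_\nu(k),w_\nu(k')\ne0$, condition (T) applied to $\beta=\tau_\nu\gamma_{k'}$ shows that $w_\nu$ is constant on $[k,k']$.

Thus $w_\nu$ is plus or minus the indicator function of an interval, and $|\sum_{i\in J}(-1)^iw_\nu(k_i)|\le1$. Now (13) gives
$$|\Delta|\le1+\sum_\nu|a_\nu|\le3C.$$
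This proves (12) and the claim. ∎

Apply Lemma 3.3(b) to $(z_i)$, with constant $3C$, $A=8$ and $s=s_j$. We obtain
$$\Big\|\sum_{i\le d}(-1)^ix_i\Big\|\le27C\,\frac{n_j}{m_j^2}.$$
The $x_i$ are successive blocks of the sequence spanning $Y$. By (11), the unconditional constant of that sequence is at least $m_j/(27C)$. The constant $C$ does not depend on the odd integer $j$, so the sequence is not unconditional. This completes the proof of Theorem 3.1. ∎

**Proof of Theorem A.** Put
$$u_\alpha=\sum_n2^{-n}e_{(n,\alpha)}\in Z,\qquad X=\overline{\operatorname{span}}\{u_\alpha:\alpha<\kappa\}.$$
The space $X$ is reflexive. It has density $\kappa$, since the $u_\alpha$ are linearly independent and $\frac12$-separated.

Every $x\in X$ satisfies $x(n)=2x(n+1)$. Hence the $n$th level map on $X$ factors through the inclusion
$$\ell_{1+1/(n+1)}(\kappa)\to\ell_{1+1/n}(\kappa).$$
This inclusion is strictly singular, because the two spaces have no isomorphic infinite-dimensional subspaces. So the projection onto the first $k$ levels is strictly singular on $X$, for every $k$.

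Suppose $X$ contains an unconditional basic sequence. By strict singularity, it has a normalized block basis $(w_k)$ such that the first $k$ levels of $w_k$ have norm at most $2^{-k}$. By the principle of small perturbations, a subsequence of $(w_k)$ is equivalent to a block sequence in $Z_0$. That block sequence is unconditional, contradicting Theorem 3.1. ∎

## 6. Proof of Theorem B

As in [AM, BLT], we take the diagonal of a Tsirelson sum. The construction in [BLT] needs products of compact families on $\kappa$, which are obtained there below the first Mahlo cardinal. We use a single family, and replace the products by a condition on the sizes of coefficients.

Fix a colouring $[\kappa]^{<\omega}\to2$ with no infinite homogeneous set, and let $\mathcal F$ be the family of finite homogeneous sets. As in [LT, §7], $\mathcal F$ is hereditary, is compact in $2^\kappa$, and contains the singletons. By Ramsey's theorem, every infinite subset of $\kappa$ contains members of $\mathcal F$ of every finite size.

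For a lattice norm $N$ on $c_{00}(\kappa)$, let $N^*$ be the dual norm on $c_{00}(\kappa)$. We say that $N$ has an *upper $p$-estimate* if $N(\sum x_i)^p\le\sum N(x_i)^p$ for disjointly supported $x_i$. Lower estimates are defined by the reverse inequality. An upper $p$-estimate for a norm is equivalent to a lower estimate for its dual with the conjugate exponent.

### A sequence of norms

Call disjointly supported $g_1,\dots,g_d\in c_{00}(\kappa)$ **separated** if
$$\|g_{r'}\|_\infty\le|g_r(\alpha)|/d\qquad\text{whenever }r<r'\text{ and }\alpha\in\operatorname{supp}g_r.$$
Zero terms are allowed. The condition is preserved by restricting to a set, by changing signs of coordinates, and by multiplying all terms by one scalar. Define
$$N_0(x)=\sup_{s\in\mathcal F}\|1_sx\|_2,$$
$$N_{n+1}(x)=\sup\Big\{\sum_rg_r(x):\ (g_r)\text{ separated},\ \sum_rN_n^*(g_r)^2\le1\Big\}.$$
These are lattice norms, and $\|\cdot\|_\infty\le N_0\le N_1\le\dots\le\|\cdot\|_2$.

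Each $N_n$ has an upper $2$-estimate. This is clear for $N_0$. For the inductive step, let $x,y$ be disjoint, and let $g_r',g_r''$ be the restrictions of $g_r$ to their supports. Put $a^2=\sum N_n^*(g_r')^2$ and $b^2=\sum N_n^*(g_r'')^2$, with $a,b\ge0$. The lower $2$-estimate for $N_n^*$ gives $a^2+b^2\le1$. Moreover
$$\sum_rg_r(x+y)\le aN_{n+1}(x)+bN_{n+1}(y),$$
and Cauchy–Schwarz finishes the step.

**Lemma 6.1.** *If $(x_k)$ is disjointly supported and $N_n(x_k)\le1$ for all $k$, then*
$$\inf\Big\{N_n\Big(\sum a_kx_k\Big):\ a\in c_{00},\ \|a\|_2=1\Big\}=0.$$

*Proof.* Let $n=0$. The functions $s\mapsto\|1_sx_k\|_2^2$ are continuous, uniformly bounded and pointwise null on the compact space $\mathcal F$. So they are weakly null in $C(\mathcal F)$. By Mazur's theorem they have uniformly small convex combinations, which is the assertion.

Assume the lemma for $n$, and suppose $N_{n+1}(x_k)\le1$. Fix $m$. Choose alternately successive blocks $w_1,\dots,w_m$ of $(x_k)$, each with $\ell_2$-normalized coefficients, and integers $1=d_0<d_1<\dots<d_m$, such that
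$$N_n(w_i)\le\frac1{md_{i-1}},\qquad\|w_i\|_1\le\frac{d_i}m.$$
The upper $2$-estimate gives $N_{n+1}(w_i)\le1$.

Let $g=\sum_{r\le d}g_r$ be as in the definition of $N_{n+1}$. If $d\le d_{i-1}$, then $|g(w_i)|\le dN_n(w_i)\le1/m$. Suppose instead that $d\ge d_i$. The first nonzero $g_r$ contributes at most $1/m$ to $g(w_i)$, and the rest of $g$ has supremum norm at most $1/d$. So $|g(w_i)|\le2/m$.

At most one $i$ falls under neither case. Hence $N_{n+1}(m^{-1/2}\sum w_i)\le3m^{-1/2}$. ∎

### The space

To obtain uniform convexity we interpolate with $\ell_2$. For a lattice norm $N$, put
$$\widetilde N(z)=\inf\{(N(x)\|u\|_2)^{1/2}:\ z^2\le|xu|\}.$$
This Calderón product is a lattice norm, and Lozanovskii's duality theorem [Lo] states that $(\widetilde N)^*=\widetilde{N^*}$. Only the finite-dimensional case is needed, since the infimum is attained with $x,u$ supported in $\operatorname{supp}z$. We record three consequences.

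- The norms $\widetilde N_n$ increase with $n$. They satisfy $N_0\le\widetilde N_n\le\|\cdot\|_2$, the first inequality by Cauchy–Schwarz.
- Suppose the $z_k$ are disjoint and $\widetilde N_n(z_k)\le1$. Factor $z_k^2\le|x_ku_k|$ on $\operatorname{supp}z_k$, with $N_n(x_k),\|u_k\|_2\le1$. Then $\widetilde N_n(\sum a_kz_k)^2\le N_n(\sum a_kx_k)\|a\|_2$. So $\widetilde N_n$ has an upper $2$-estimate and satisfies Lemma 6.1.
- The same factorization for $N_n^*$, now with coefficients $|a_k|^{4/3}$ and $|a_k|^{2/3}$ and the triangle inequality for $N_n^*$, gives $\widetilde{N_n^*}$ an upper $4/3$-estimate. So $\widetilde N_n$ has a lower $4$-estimate.

Let $(\mathsf t_n)_{n\ge1}$ be the unit vector basis of the $2$-convexified Tsirelson space $\mathsf T$. This basis is normalized and $1$-unconditional. The space $\mathsf T$ is $2$-convex with constant $1$, is $4$-concave, and has no subsymmetric basic sequence (see [CS]).

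Let $X$ be the completion of $c_{00}(\kappa)$ under
$$\|z\|=\Big\|\sum_{n\ge1}2^{-n}\widetilde N_n(z)\,\mathsf t_n\Big\|_{\mathsf T}.$$
It has density $\kappa$, and the unit vectors form an unconditional basis. By the convexity and concavity of $\mathsf T$, it has an upper $2$-estimate and, up to a constant, a lower $4$-estimate. Such a lattice has an equivalent uniformly convex norm [LTz, 1.d.8, 1.f.1, 1.f.7].

We will use the following observation.

$(*)$ *A seminormalized sequence $(w_k)$ in $c_{00}(\kappa)$ with $\widetilde N_n(w_k)\to0$ for every $n$ is not a subsymmetric basic sequence.*

Indeed, $z\mapsto(2^{-n}z)_n$ embeds $X$ isometrically in the $\mathsf T$-sum of the spaces with norms $\widetilde N_n$. There, a subsequence of $(w_k)$ is a small perturbation of a sequence supported on successive intervals of indices $n$. That subsequence is equivalent to a block basis of $(\mathsf t_n)$, so it is not subsymmetric.

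### No subsymmetric sequences

Suppose $X$ contains a subsymmetric basic sequence $(z_k)$. By reflexivity it is weakly null. After passing to a subsequence and perturbing, we may assume that the $z_k$ have disjoint finite supports. By $(*)$, we may also assume that $\widetilde N_n(z_k)\ge\varepsilon$ for all $k$, for some $n$ and some $\varepsilon>0$.

We show that $(z_k)$ dominates the unit vector basis of $\ell_2$. By subsymmetry, it suffices to find $\delta>0$ with the following property: for every $d$ and every unit vector $a\in\ell_2^d$ with positive entries, there are $k_1<\dots<k_d$ with $\|\sum a_rz_{k_r}\|\ge\delta$.

*Case 1: $\|z_k\|_\infty\not\to0$.* There is $\eta>0$ such that, for infinitely many $k$, some $\alpha_k$ has $|z_k(\alpha_k)|\ge\eta$. Choose the $k_r$ among these so that $\{\alpha_{k_1},\dots,\alpha_{k_d}\}\in\mathcal F$. Then $N_0(\sum a_rz_{k_r})\ge\eta$, so $\delta=\eta/2$ works.

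*Case 2: $\|z_k\|_\infty\to0$.* By duality there are $f_k,v_k\ge0$, supported in $\operatorname{supp}z_k$, with
$$N_n^*(f_k)\le1,\qquad\|v_k\|_2\le1,\qquad\sum_\alpha\sqrt{f_k(\alpha)v_k(\alpha)}\,|z_k(\alpha)|\ge\varepsilon.$$
Since $\|f_k\|_2\le1$, at most $\|z_k\|_\infty^{-1/2}$ coordinates of $f_k$ exceed $\|z_k\|_\infty^{1/4}$. Deleting them lowers the last sum by at most $\|z_k\|_\infty^{1/2}$. So, discarding finitely many $k$, we may assume that $\|f_k\|_\infty\to0$ and that the sum is at least $\varepsilon/2$.

We can now choose $k_1<\dots<k_d$ so that $(a_rf_{k_r})_{r\le d}$ is separated. Then $f=\sum a_rf_{k_r}$ satisfies $N_{n+1}^*(f)\le1$, and $v=\sum a_rv_{k_r}$ satisfies $\|v\|_2\le1$. Testing against $\sqrt{fv}$ gives
$$\widetilde N_{n+1}\Big(\sum a_rz_{k_r}\Big)\ge\frac\varepsilon2\sum a_r^2=\frac\varepsilon2.$$
So $\delta=2^{-n-2}\varepsilon$ works.

Together with the upper $2$-estimate, this shows that $(z_k)$ is equivalent to the unit vector basis of $\ell_2$. It is bounded in each norm $\widetilde N_i$. By Lemma 6.1 for these norms, it has successive blocks $w_i$ with $\ell_2$-normalized coefficients such that $\widetilde N_i(w_i)\to0$. The sequence $(w_i)$ is again equivalent to the basis of $\ell_2$, so it is subsymmetric. This contradicts $(*)$ and proves Theorem B. ∎
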